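\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\Kh}{\mathit{Kh}}
\newcommand{\BN}{\mathit{BN}}
\newcommand{\slk}{\mathit{sl}}
\newcommand{\lk}{\mathit{lk}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\sad}{\mathsf{s}}

\begin{document}

\title{Plamenevskaya's invariant and symplectic cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the map on Khovanov homology induced by any symplectic cobordism between transverse links in the standard contact 3-sphere preserves Plamenevskaya's invariant up to sign, and likewise for its refinement in Bar-Natan homology. This was previously known for ascending cobordisms with positive critical points. As a consequence, these invariants obstruct Lagrangian cobordisms of every genus, decomposable or not.
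\end{abstract}

\maketitle

\section{Introduction}

Working with closed braid diagrams, Plamenevskaya \cite{Pla} assigned to each transverse link $T$ in the standard contact 3-sphere a class $\psi(T)$ in the Khovanov homology $\Kh(T)$. It is the reduction modulo $H$ of a class $\beta(T)$ in the Bar-Natan homology $\BN(T)$, a module over $\Z[H]$. This refinement was studied by Lipshitz, Ng and Sarkar \cite{LNS} and by Collari \cite{Col}.

A cobordism $\Sigma$ from $T_-$ to $T_+$, read from top to bottom, induces a map $F_\Sigma:\BN(T_+)\to\BN(T_-)$. A basic question is whether $F_\Sigma$ respects the transverse invariants when $\Sigma$ is symplectic; see \cite[Section 5.2]{Zha}. Hayden and Sundberg \cite[Theorem 1.3]{HS} proved that $\psi$ is preserved if $\Sigma$ is \emph{ascending with positive critical points}. Such a surface is built from transverse isotopies, births and positive bands, so it is ribbon. A general symplectic cobordism is not ribbon, as one sees by perturbing the Lagrangian concordances of Dimitroglou Rizell and Golovko \cite{DG1}. We answer the question with no hypothesis on $\Sigma$:

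\begin{theorem}\label{thm:main}
Let $\Sigma$ be a symplectic cobordism from $T_-$ to $T_+$ in the symplectization of $(S^3,\xi_{std})$. Then, with integer coefficients,
\[
F_\Sigma(\beta(T_+))=\pm\beta(T_-)\qquad\text{and}\qquad F_\Sigma(\psi(T_+))=\pm\psi(T_-).
\]
\end{theorem}

The filtered invariants $\psi_{p,q}$ of \cite{LNS} are derived from $\beta$. So is Collari's invariant $c$, the largest $j$ for which $\beta$ is divisible by $H^j$.

\begin{corollary}\label{cor:obstruct}
Suppose there is a symplectic cobordism from $T_-$ to $T_+$, and fix any coefficient ring. If $\psi(T_+)=0$ then $\psi(T_-)=0$. The same holds for each $\psi_{p,q}$, and $c(T_+)\le c(T_-)$.
\end{corollary}

Rasmussen's analysis of Lee's classes \cite{Ras} proves the first equality of Theorem \ref{thm:main} modulo $H$-torsion. The whole difficulty is the torsion, which may well survive in $\Kh(T_-)$.

Our approach is modelled on the way Tovstopyat-Nelip \cite{TN}, extending work of Baldwin, Vela-Vick and V\'ertesi \cite{BVV}, identifies two transverse invariants in knot Floer homology. He adjoins to a braid a cable of its axis, which filters the Floer complex, and shows that each invariant comes from the generator of a rank one group in the lowest filtration level. A filtered isomorphism must then match the two invariants, and need never be computed. We use this idea to evaluate $F_\Sigma$ without decomposing $\Sigma$ into standard pieces. There are three steps.

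First, adjoining many parallel copies of the axis to a closed braid raises the homological degree of every resolution except the oriented one. The class $\beta$ then lies in the lowest degree, where there is no torsion, and so it is preserved by any suitable cobordism (Section \ref{sec:reform}). A related characterization of $\psi$ by the annular filtration appears in \cite{Rob,BP,GLW}.

Second, the copies of the axis must be extended across the cobordism. In Section \ref{sec:divisor} we do this with a Donaldson divisor $D$ which meets $\Sigma$ positively. Near the negative end, $D$ is a small perturbation of a grid of vertical and horizontal disks. The vertical disks are bounded by copies of the axis, and there are enough of them to outweigh the crossings created by the horizontal ones.

Third, $D$ must be discarded. For this we use the Batson--Seed deformation \cite{BS}, in the spirit of Gujral and Levine \cite{GL}. Inverting the deformation parameter makes the intersections of $\Sigma$ with $D$ invisible, and it loses no information about a split link.

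\subsection{Lagrangian cobordisms}
Ekholm, Honda and K\'alm\'an \cite[Question 9.7]{EHK} asked how the Khovanov maps of Lagrangian surfaces are related to $\psi$. For an oriented Legendrian link $\Lambda$, let $\beta(\Lambda)$ and $\psi(\Lambda)$ denote the invariants of its positive transverse push-off. Martin, Petkova and Winkeler \cite{MPW} proved that $\psi$ and its filtered refinements are preserved by \emph{decomposable} Lagrangian cobordisms. Non-decomposable cobordisms are now known to exist, even between fillable knots \cite{DG1,DG2,Gol}. The following covers them as well.

\begin{theorem}\label{thm:lag}
Let $L$ be an oriented Lagrangian cobordism from $\Lambda_-$ to $\Lambda_+$ with cylindrical ends, not necessarily exact, each component of which meets $\Lambda_+$. Then $F_L(\beta(\Lambda_+))=\pm\beta(\Lambda_-)$ and $F_L(\psi(\Lambda_+))=\pm\psi(\Lambda_-)$.
\end{theorem}

For the corresponding questions in Floer theory see \cite{BSi,BLW,JMZ}; the arguments there rely either on gauge theory or on a decomposition into elementary cobordisms. We do not address whether the obstructions of Corollary \ref{cor:obstruct} are stronger than those coming from the self-linking number and the $s$-invariant, a question discussed in \cite{MPW}.

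\section{Contact preliminaries}\label{sec:contact}

\subsection{Transverse links and symplectic cobordisms}
We identify the symplectization of $(S^3,\xi_{std})$ with $\C^2\smallsetminus\{0\}$, with coordinates $(z,w)$ and the standard form $\omega$. Transverse links are non-empty and positively oriented. A link is transverse exactly when the cone on it is symplectic.

A \emph{symplectic cobordism} from $T_-$ to $T_+$ is a properly embedded symplectic surface $\Sigma\subset\C^2\smallsetminus\{0\}$ which agrees with the cone on $T_-$ near $0$ and with the cone on $T_+$ near infinity. We also regard $\Sigma$ as a compact surface in $[0,1]\times S^3$, with $T_+$ at the top. The following facts are standard; see \cite[Section 2]{EG}.
\begin{itemize}
\item The trace of a transverse isotopy, traversed slowly enough, is a symplectic cobordism. Two symplectic cobordisms can be stacked after dilating the upper one.
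\item We have $\chi(\Sigma)=\slk(T_-)-\slk(T_+)$.
\item Every component of $\Sigma$ meets $T_+$, by Stokes' theorem.
\end{itemize}

A \emph{closed braid} is a link in the complement of the \emph{axis} $\{z=0\}$ along which $\arg z$ increases. Every transverse link is transversely isotopic to a closed braid, and its self-linking number is then the writhe minus the number of strands \cite{Ben}. We use $\slk$ for this quantity for any closed braid.

For a subset $S\subset \C^2$, put $S^\varepsilon=\{(z,\varepsilon w):(z,w)\in S\}$. If $T$ is a transverse closed braid and $0<\varepsilon\le1$, then $T^\varepsilon$, projected radially to $S^3$, is again a transverse closed braid.

\begin{lemma}\label{lem:squeeze}
Let $S\subset\C^2\smallsetminus\{0\}$ be a properly embedded oriented surface which is conical near $0$ and near infinity. Suppose that the projection of $S$ to the $z$-plane is an orientation preserving immersion away from finitely many points, near which $S$ is a complex curve. Then $S^\varepsilon$ is symplectic for all small $\varepsilon>0$.
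\end{lemma}
\begin{proof}
The form $\omega$ on $S^\varepsilon$ pulls back to $\omega_z+\varepsilon^2\omega_w$ on $S$, where $\omega_z$ and $\omega_w$ are the area forms of the two factors. This is positive near the exceptional points. Elsewhere $\omega_z>0$, and $\omega_w/\omega_z$ is bounded by compactness and dilation invariance.
\end{proof}

\subsection{Hats}
Let $O_d$ denote a union of $d$ Hopf fibers. It is isotopic to the closure of the full twist $\Delta_d^2=(\sigma_1\cdots\sigma_{d-1})^d$. Adapting the terminology of Etnyre and Golla, we call a symplectic cobordism from $T$ to some $O_d$ a \emph{hat} for $T$. The next lemma is essentially contained in \cite{EG}.

\begin{lemma}\label{lem:hat}
Every transverse link has a hat.
\end{lemma}
\begin{proof}
We may assume that $T$ is the closure of a braid word $b$ on $n$ strands. Let $d\ge n$ exceed the length of $b$. Deleting the negative letters of $b$ leaves a positive word, from which $(\sigma_1\cdots\sigma_{d-1})^d$ is obtained by inserting positive letters. Each deletion or insertion multiplies the braid on the right by a conjugate of a generator. So $\Delta_d^2$ is $b$ times a product of conjugates of generators.

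Over $|z|\le1$, let $S$ consist of the cone on $T$ and $d-n$ disks $\{w=\text{const}\}$ far from it. Over $|z|\geq 2$, let $S$ consist of $d$ complex lines through the origin. The factorization above joins these pieces by a braided surface over $1\le|z|\le2$ with positive branch points, near which it is a complex curve \cite{Rud}. By Lemma \ref{lem:squeeze}, $S^\varepsilon$ is a hat for $T^\varepsilon$, which is transversely isotopic to $T$.
\end{proof}

\subsection{Approximately holomorphic sections}
Let $(V,\omega,J)$ be a closed symplectic manifold with a compatible almost complex structure, and let $\mathcal L$ be a Hermitian line bundle with a connection of curvature $-2\pi i\omega$. Call a section $s$ of $\mathcal L^k$ \emph{$c$-bounded} if
\[
|\nabla^js|\le ck^{j/2}\quad(j=0,1,2),\qquad\qquad|\nabla^j\bar\partial s|\le ck^{j/2}\quad(j=0,1).
\]
It is \emph{$\eta$-transverse along} a submanifold $Y$ if, at each point of $Y$, either $|s|\ge\eta$ or $\nabla s|_{TY}$ has a right inverse of norm at most $(\eta\sqrt k)^{-1}$. We need Mohsen's relative version of the theorem of Donaldson \cite{Don} and Auroux \cite{Aur}.

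\begin{theorem}[{\cite[Section 1]{Moh}}]\label{thm:mohsen}
Let $Y\subset V$ be a compact submanifold, and let $c,\delta>0$. There exist $\eta>0$ and $k_0$ with the following property. If $k\ge k_0$ and $s$ is a $c$-bounded section of $\mathcal L^k$, then there is a $\delta$-bounded section $t$ such that $s+t$ is $\eta$-transverse along $Y$.
\end{theorem}

\section{Khovanov background}\label{sec:kh}

\subsection{Bar-Natan homology}
Let $R=\Z[H]$ and $\mathcal A=R[X]/(X^2-HX)$. We work in Bar-Natan's category of dotted cobordisms \cite{BN}, in which a dot acts by $X$ and a neck is equal to $X\otimes1+1\otimes X-H$. Both $X$ and $H$ have quantum degree $-2$. Bidegrees are written as (homological, quantum).

An oriented crossing has an oriented resolution $\mathsf O$ and an unoriented one $\mathsf U$. Its complex is $\mathsf O\to\mathsf U$ if the crossing is positive and $\mathsf U\to\mathsf O$ if it is negative. In both cases the arrow is the saddle $\sad$, and $\mathsf O$ lies in homological degree $0$. The complex $C(\Gamma)$ of a diagram $\Gamma$ is the planar tensor product of these. For a link diagram its homology is $\BN(\Gamma)$, and the homology of $C(\Gamma)/H$ is $\Kh(\Gamma)$.

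A cobordism $\Sigma$ induces maps $F_\Sigma$ on $\BN$ and $\Kh$ of bidegree $(0,\chi(\Sigma))$, computed from a movie which we always read from top to bottom. Up to sign they depend only on the isotopy class of $\Sigma$ rel boundary in $[0,1]\times S^3$ \cite{BN,MWW,LS}.

Give $\Gamma$ the checkerboard shading in which the unbounded region is white. For an edge $e$, let $x_e=X$ if the region to the left of $e$ is black, and $x_e=H-X$ otherwise. This label is constant along each Seifert circle. Labelling the circles of the oriented resolution in this way gives a chain $\beta(\Gamma)$. The two circles meeting at a crossing have labels $X$ and $H-X$, whose product is zero, so
\begin{equation}\label{eq:killed}
\text{the saddle at any crossing annihilates }\beta(\Gamma).
\end{equation}
Thus $\beta(\Gamma)$ is a cycle. Its bidegree is $(0,\slk(\Gamma))$, where $\slk(\Gamma)$ is the writhe minus the number of Seifert circles. Every other orientation $o$ of $\Gamma$ gives a cycle $\beta_o(\Gamma)$ in the same way, and these form a basis of $H^{-1}\BN(\Gamma)$ \cite{Lee,San}.

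The map induced by a braid isotopy of closed braids sends $\beta$ to $\pm\beta$ \cite{LNS,Col,San}. For a transverse link $T$, the class $\beta(T)$ is obtained by transporting $\beta$ along a transverse isotopy from a closed braid, and $\pm\psi(T)$ is its reduction modulo $H$. We prove Theorem \ref{thm:main} for arbitrary choices of these isotopies.

We also allow movies to contain crossing changes from positive to negative. To such a move we assign the chain map $\kappa_0$, of bidegree $(0,-2)$, which is the identity on $\mathsf O$ and zero on $\mathsf U$.

\begin{lemma}\label{lem:lee}
Let $M$ be a movie from $\Gamma_+$ to $\Gamma_-$ with $p$ such crossing changes, describing an immersed oriented surface $S$. Suppose that every component of $S$ meets $\Gamma_+$ and that $\chi(S)-2p=\slk(\Gamma_-)-\slk(\Gamma_+)$. Then $F_M(\beta(\Gamma_+))=\pm\beta(\Gamma_-)$ in $H^{-1}\BN(\Gamma_-)$.
\end{lemma}
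\begin{proof}
This is Rasmussen's argument \cite[Proposition 4.1]{Ras}, in the form given in \cite[Section 3.2]{San}. A Reidemeister or Morse move sends $\beta_o$ to a sum of terms $\pm H^j\beta_{o'}$, one for each extension of $o$ over the elementary cobordism. The map $\kappa_0$ sends $\beta_o$ to $\beta_o$ if the crossing is positive for $o$, and to zero otherwise. The orientation of $\Gamma_+$ has exactly one extension over $S$, so $F_M(\beta(\Gamma_+))=\pm H^j\beta(\Gamma_-)$. Comparing quantum degrees gives $j=0$.
\end{proof}

\subsection{The Batson--Seed deformation}
A diagram is \emph{two-colored} if each component is labelled $T$ or $K$. A crossing is \emph{mixed} if it involves both colors. The construction below is due to Batson and Seed \cite{BS}; for tangles and cobordisms see \cite{GL}, and compare \cite{GH}. Since we need it over $\Z[H]$ and with a graded parameter, we include proofs.

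Let $y$ be a variable of bidegree $(2,2)$. Consider a strand passing through a crossing, with incoming edge $e$ and outgoing edge $e'$. By neck cutting, $\sad^2=X_e+X_{e'}-H$ on both resolutions, where $X_e$ is a dot on $e$. Hence
\[
x_{e'}-x_e=\mu\,\sad^2,
\]
where the sign $\mu$ is determined by the shading to the left of $e'$. The two strands at a crossing have opposite signs $\mu$.

At each mixed crossing, add to the differential the backward arrow $\mu y\sad$, where $\mu$ is the sign of the $K$-strand. Leave the other crossings alone. At every crossing the new differential squares to $y\sum(x_{e'}-x_e)$, summed over the $K$-strands there. Let $(C_y(\Gamma),\dd_y)$ be the tensor product over all crossings, with Koszul signs. The sums telescope, so $\dd_y^2$ is $y$ times a signed sum of the labels $x_e$ at the endpoints of the $K$-strands. For a tangle this operator commutes with all cobordisms, so $C_y(\Gamma)$ is a curved complex, and chain maps and homotopies make sense as usual. For a link $\dd_y^2=0$, and we write $\BN_y(\Gamma)$ for the homology. We have $C_y(\Gamma)/y=C(\Gamma)$, and $\beta(\Gamma)$ is a $\dd_y$-cycle by \eqref{eq:killed}.

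Changing a mixed crossing from positive to negative does not affect $\mu$. It replaces the arrows $\sad:\mathsf O\to\mathsf U$ and $\mu y\sad:\mathsf U\to\mathsf O$ by $\mu y\sad:\mathsf O\to\mathsf U$ and $\sad:\mathsf U\to\mathsf O$. Therefore
\[
\kappa=\mathrm{id}_{\mathsf O}\oplus\mu y\,\mathrm{id}_{\mathsf U}
\]
is a chain map of bidegree $(0,-2)$. It reduces to $\kappa_0$ modulo $y$, sends $\beta$ to $\beta$, and is an isomorphism once $y$ is inverted.

Let $\Gamma^\flat$ be the \emph{layered} diagram obtained by changing mixed crossings of $\Gamma$ so that $T$ always passes over $K$. Applying $\kappa^{\pm1}$ at each changed crossing gives an isomorphism
\[
\Phi:y^{-1}C_y(\Gamma)\to y^{-1}C_y(\Gamma^\flat),\qquad\Phi(\beta(\Gamma))=\beta(\Gamma^\flat).
\]
Its homological degree is zero, and its quantum degree is the change in writhe.

A \emph{two-colored movie} consists of Reidemeister moves, Morse moves involving one color, and changes of mixed crossings from positive to negative. Layering every frame of such a movie $M$ gives a movie $M^\flat$ without crossing changes.

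\begin{lemma}\label{lem:moves}
Each two-colored movie $M$ induces a chain map $F^y_M$ on $C_y$, of the same bidegree as $F_M$, whose reduction modulo $y$ is homotopic to $\pm F_M$. Reidemeister moves induce homotopy equivalences. After inverting $y$,
\[
\Phi\circ F^y_M\simeq\pm F^y_{M^\flat}\circ\Phi.
\]
\end{lemma}
\begin{proof}
It suffices to treat a single move. For a crossing change we use $\kappa$, and the formula holds by the definition of $\Phi$. A move involving one color takes place in a disk with no mixed crossings. There we use the usual map, which commutes with $\Phi$.

It remains to consider a Reidemeister II or III move involving both colors. The tangles $a,a'$ before and after the move can be viewed as diagrams of the same braid on $r\le3$ strands, with strands oriented in either direction.

We claim that $C_y(a_0)\simeq C_y(1)$ for any two-colored diagram $a_0$ of the trivial braid. Since $C(a_0)\simeq C(1)$, in the idempotent completion $C(a_0)$ is the direct sum of $C(1)$ and the cone of an isomorphism $Z\to Z'$. The component of $\dd_y$ from $Z$ to $Z'$ is still an isomorphism, because the correction term lowers the homological degree of a bounded complex. Gaussian elimination cancels $Z$ against $Z'$. What remains is $C(1)\otimes\Z[y]$, which lies in even degrees and so has zero differential. This proves the claim.

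It follows that tensoring with $C_y(a)$ is an equivalence of homotopy categories, with inverse given by $C_y(a^{-1})$. It also follows that $C_y(a)\simeq C_y(aa^{-1}a')\simeq C_y(a')$, and we use this equivalence to define $F^y_M$. The graded endomorphism ring of $C_y(a)$ in the homotopy category is that of $C_y(1)$, namely $\mathcal A^{\otimes r}[y]$. Its part of bidegree $(0,0)$ is $\Z\cdot\mathrm{id}$, and this remains true after inverting $y$ or setting $y=0$. In all three settings, two homotopy equivalences out of $C_y(a)$ with the same target and bidegree therefore agree up to sign and homotopy.

With $y=0$, this identifies the reduction of $F_M^y$ with $\pm F_M$. With $y$ inverted, it identifies the local parts of $\Phi\circ F^y_M$ and $\pm F^y_{M^\flat}\circ\Phi$; their bidegrees agree because the move preserves the writhe. Outside the disk the two maps are equal.
\end{proof}

\begin{proposition}\label{prop:layer}
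Let $M$ be a two-colored movie from $\Gamma_+$ to $\Gamma_-$. If $F^y_M(\beta(\Gamma_+))=\pm\beta(\Gamma_-)$ in $\BN_y(\Gamma_-)$, then $F_{M^\flat}(\beta(\Gamma_+^\flat))=\pm\beta(\Gamma_-^\flat)$ in $\BN(\Gamma_-^\flat)$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:moves}, $F^y_{M^\flat}(\beta(\Gamma_+^\flat))=\pm\beta(\Gamma_-^\flat)$ after inverting $y$. The diagram $\Gamma_-^\flat$ is related by Reidemeister moves to one with no mixed crossings, whose deformed complex is $C\otimes\Z[y]$. So $\BN_y(\Gamma_-^\flat)$ has no $y$-torsion, and the equality holds before inverting $y$. Now reduce modulo $y$.
\end{proof}

\section{A reformulation of the invariant $\beta$}\label{sec:reform}

In this section we show that adjoining copies of the axis characterizes $\beta$. We then deduce a smooth criterion for a cobordism to preserve it.

\begin{definition}
An oriented link $L$ is \emph{non-negative} if $\Kh^i(L;\Z)=0$ for all $i<0$.
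\end{definition}

A link with a positive diagram is non-negative. For a braid $b$ on $r$ strands, let $L(b,m)$ be the union of its closure with $m$ parallel, mutually unlinked copies of the axis, each linking $b$ positively. This link is itself the closure of a braid on $r+m$ strands, in which each copy of the axis becomes one strand encircling $b$. The next proof pulls turnbacks through crossings, as in Rozansky's study of infinite twists \cite{Roz}.

\begin{lemma}\label{lem:axis}
If $b$ is a braid word with $\nu$ negative letters and $2m\ge\nu$, then $L(b,m)$ is non-negative.
\end{lemma}
\begin{proof}
Draw the copies of the axis as $m$ consecutive belts around the $r$ strands, just above $b$. Each belt passes once over and once under all the strands, and all its crossings are positive. Filter the Khovanov complex by the resolutions $u$ of the crossings of $b$, and let $|u|$ be the number of $1$-resolutions in $u$. The graded piece at $u$ is the cube of resolutions of the belt crossings, placed so as to begin in homological degree $|u|-\nu$.

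For the oriented resolution, $|u|=\nu$, so the piece lies in non-negative degrees. Any other resolution of $b$ contains an arc joining two adjacent endpoints at the top of $b$. After moving any closed circles aside, pull this arc up through all the belts. This takes $2m$ Reidemeister II moves. Each removes two crossings and raises by one the degree in which the cube begins. So the homology of this piece lies in degrees at least $|u|-\nu+2m\ge0$.
\end{proof}

\begin{remark}
If $2m>\nu$, only the oriented resolution contributes to $\Kh^0$. The part of $\Kh^0(L(b,m))$ of lowest quantum degree then has rank one, and is generated by the reduction of $\beta$. This is our counterpart of the extremal group in \cite{BVV,TN}. We need only the following form of uniqueness.
\end{remark}

\begin{proposition}\label{prop:unique}
Let $\Gamma$ be a two-colored diagram of a non-negative link. Then both maps
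\[
\BN_y^0(\Gamma)\to\BN^0(\Gamma)\to H^{-1}\BN^0(\Gamma)
\]
are injective. In particular, $\beta(\Gamma)$ is determined in either group by its image in $H^{-1}\BN^0(\Gamma)$.
\end{proposition}
\begin{proof}
Consider the exact sequence $\Kh^{i-1}\to\BN^i\xrightarrow{H}\BN^i\to\Kh^i$. For $i=0$ it shows that $H$ is injective on $\BN^0$. For $i<0$ it shows that $H$ is surjective on the finitely generated graded $R$-module $\BN^i$, so $\BN^i=0$.

Next consider the exact sequence $\BN_y^{i-2}\xrightarrow{y}\BN_y^i\to\BN^i$. Since $C_y$ is bounded below, induction gives $\BN_y^i=0$ for $i<0$. The case $i=0$ then shows that the first map is injective.
\end{proof}

Together with Lemma \ref{lem:lee}, this gives:

\begin{corollary}\label{cor:isotopy}
Any isotopy between two diagrams of a non-negative link with the same value of $\slk$ sends $\beta$ to $\pm\beta$.\qed
\end{corollary}

\begin{proposition}\label{prop:criterion}
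Let $\Sigma$ and $D$ be smooth oriented cobordisms in $[0,1]\times S^3$, from $T_-$ to $T_+$ and from $K_-$ to $K_+$, where $T_-\cup K_-$ and $T_+\cup K_+$ are closed braids. Suppose that:
\begin{enumerate}
\item $\Sigma$ and $D$ meet transversely and positively, and every component of each meets the top;
\item $\chi(\Sigma)=\slk(T_-)-\slk(T_+)$ and $\chi(D)=\slk(K_-)-\slk(K_+)$;
\item $T_-\cup K_-$ is non-negative, and $T_+$ and $K_+$ are positive braids;
\item $K_-$ bounds an oriented surface $D_0\subset B^4$ without closed components, with $\chi(D_0)=-\slk(K_-)$.
\end{enumerate}
Then $F_\Sigma(\beta(T_+))=\pm\beta(T_-)$.
\end{proposition}
\begin{proof}
Let $\Gamma_\pm$ be braid diagrams of $T_\pm\cup K_\pm$, and choose a generic movie $M$ of $\Sigma\cup D$ from $\Gamma_+$ to $\Gamma_-$. Read downwards, a positive intersection point lowers the linking number, so it changes a mixed crossing from positive to negative. Hence $M$ is a two-colored movie with
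\[
p=\lk(T_+,K_+)-\lk(T_-,K_-)
\]
crossing changes. Since $\slk(\Gamma_\pm)=\slk(T_\pm)+\slk(K_\pm)+2\lk(T_\pm,K_\pm)$, conditions (1) and (2) allow us to apply Lemma \ref{lem:lee}. By (3) and Proposition \ref{prop:unique}, the resulting equality $F^y_M(\beta(\Gamma_+))=\pm\beta(\Gamma_-)$ holds in $\BN_y(\Gamma_-)$. Proposition \ref{prop:layer} now gives
\begin{equation}\label{eq:layered}
F_{M^\flat}(\beta(\Gamma_+^\flat))=\pm\beta(\Gamma_-^\flat).
\end{equation}

The movie $M^\flat$ describes a copy of $\Sigma$ in an upper half-space and a copy of $D$ in the lower half-space. We extend it at both ends, moving only the lower layer.

At the top, begin with the diagram in which $K_+$ is drawn far away from $T_+$, and translate $K_+$ into its position in $\Gamma_+^\flat$. The split union of $T_+$ and $K_+$ is a positive link, and both diagrams have the same $\slk$. By Corollary \ref{cor:isotopy}, this isotopy sends $\beta(T_+)\otimes\beta(K_+)$ to $\pm\beta(\Gamma_+^\flat)$.

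At the bottom, shrink $K_-$ by a braid isotopy into the central region of the diagram of $T_-$. This sends $\beta(\Gamma_-^\flat)$ to $\pm\beta(T_-)\otimes\beta_o(K_-)$, where $o$ is the orientation of $K_-$ or its reverse. Then cap off $K_-$ by $D_0$ inside this region. By (4) and Lemma \ref{lem:lee}, the cap sends $\beta_o(K_-)$ to $\pm1\in R$.

By \eqref{eq:layered}, the whole cobordism sends $\beta(T_+)\otimes\beta(K_+)$ to $\pm\beta(T_-)$. On the other hand, we may compress its lower layer horizontally, rel boundary, into a neighborhood of the distant disk containing $K_+$. The projections of the two layers are then disjoint, so the induced map is $\pm F_\Sigma\otimes F_{D\cup D_0}$. Finally $F_{D\cup D_0}(\beta(K_+))=\pm1$, again by Lemma \ref{lem:lee}.
\end{proof}

\section{Extending the axis over a hat}\label{sec:divisor}

By Corollary \ref{cor:isotopy}, there is a class $\pm\beta(O_d)$ which does not depend on the isotopy used to present $O_d$ as the closure of $\Delta_d^2$. This section is devoted to the following special case of Theorem \ref{thm:main}.

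\begin{theorem}\label{thm:hat}
Let $T$ be a transverse closed braid, and let $\Sigma$ be a hat for $T$ with top $O_d$. Then $F_\Sigma(\beta(O_d))=\pm\beta(T)$.
\end{theorem}

We are free to change $\Sigma$ by a smooth isotopy rel boundary, or by the trace of a braid isotopy at the bottom. Corners will be rounded without comment.

\subsection{A normal form near the origin}\label{subsec:normal}
Let $n$ be the number of strands of $T$. The cone on $T$ is the graph of an $n$-valued function $w=|z|f(\arg z)$. Replacing $T$ by some $T^\varepsilon$, we may assume that $|f|<1/4$.

A component of $T$ with $n_j$ strands is described by a function of $z^{1/n_j}$ on the unit circle. Approximate these functions by Laurent polynomials. We obtain an $n$-valued holomorphic function near the unit circle, with pairwise distinct local branches $f_1,\dots,f_n$, whose graph over the circle is braid isotopic to $T$. Let $\mathcal G$ be the set consisting of the functions $f_i$ and $f_i-f_j$ for $i\ne j$. For a generic approximation none of these is constant. After rescaling $z$ slightly, their derivatives have no zeros on an annulus $A=\{1-a\le|z|\le1+a\}$, with $a<1/2$.

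Fix a real linear function $\ell:\C\to\R$ which is injective on $\Z[i]$.

\begin{lemma}\label{lem:polygon}
There is a polygon $\Omega\subset\C$, strictly star-shaped about $0$, with vertices in $\mathbb Q[i]$ and boundary in the interior of $A$, such that for each $g\in\mathcal G$ the derivative of $\ell\circ g$ along each closed edge of $\Omega$ is nowhere zero.
\end{lemma}
\begin{proof}
At a point $z_0$ of the unit circle, the equations $\ell(g'(z_0)v)=0$ exclude only finitely many directions $v$. Choose two allowed directions close to the tangent direction, one on each side of it. They remain allowed near $z_0$. By compactness, we can inscribe a polygon in the circle with sides so short that each can be replaced by two segments in such directions. All the conditions except rationality are open, so we may move the vertices into $\mathbb Q[i]$.
\end{proof}

Let $E$ be the number of edges of $\Omega$. Deform the cone on $T$, through $n$-valued graphs and only over $1/2\le|z|\le2$, to a surface $S$ which is the graph of $f_1,\dots,f_n$ near $A$. We may assume that $|w|<1/2$ on $S$ over $|z|\le1+a$. Fix a rational number $0<\varepsilon<1/2$ so small that $S^\varepsilon$ is symplectic (Lemma \ref{lem:squeeze}) and
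\begin{equation}\label{eq:thin}
4nE\varepsilon^2<\mathrm{area}(\Omega).
\end{equation}
Stack $S^\varepsilon$, the trace of the isotopy from $T^\varepsilon$ to $T$, and the given hat, placing the last two outside the ball of radius $3$. It suffices to prove Theorem \ref{thm:hat} for the resulting hat, which we again call $\Sigma$.

Let $Q\subset\C$ be the square with vertices $\varepsilon(\pm1\pm i)$, and put
\[
P=\Omega\times Q,\qquad P^+=\{|z|\le1+a,\ |w|\le2\varepsilon\}.
\]
We identify $\partial P$ with $S^3$ by radial projection. The link $T_-=\Sigma\cap\partial P$ is the graph of $\varepsilon f_1,\dots,\varepsilon f_n$ over $\partial\Omega$. It is a closed braid, and $\Sigma\cap P$ is the trace of a braid isotopy.

\subsection{The divisor}
Choose $\rho$ with $\pi\rho^2\in\Z$, so large that $\Sigma$ is a union of $d$ complex lines outside the ball of radius $\rho/2$. The open ball of radius $\rho$ is symplectomorphic to the complement of a line $C_\infty$ in $\CP$, by a map taking complex lines through $0$ into projective lines. The symplectic form on $\CP$ is integral; let $\mathcal L$ be a line bundle with curvature $-2\pi i\omega$.

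Remove from $\Sigma$ the part of $S^\varepsilon$ lying over $|z|<1-a$, and let $\widehat\Sigma$ be the closure in $\CP$ of what remains in the ball. It is a compact symplectic surface, and its intersection with $P^+$ is a complex curve. So there is a compatible almost complex structure $J$ on $\CP$ which is the flat structure of $\C^2$ on $P^+$, and for which $\widehat\Sigma$ and $C_\infty$ are $J$-holomorphic. Let $Y$ be a closed smooth surface obtained by capping off $\widehat\Sigma$ inside $P$.

Consider all the real lines in $\C$ which pass through a point of $\Z[i]$ and are parallel to an edge of $\Omega$ or $Q$. These directions are rational, so the union of the lines is closed, periodic and nowhere dense. Fix a point $\tau$ outside it. Let $N$ be a large multiple of the denominators of the vertices of $\Omega$ and $Q$, and put
\[
k=N^2,\qquad\Xi=\tfrac1N(\tau+\Z[i]).
\]
The distance from $\Xi$ to $\partial\Omega\cup\partial Q$ is at least $c_0/N$, for a constant $0<c_0<1/2$ independent of $N$. The numbers $m$ and $m'$ of points of $\Xi$ in $\Omega$ and in $Q$ satisfy
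\begin{equation}\label{eq:count}
m=k\cdot\mathrm{area}(\Omega)+O(N),\qquad m'=4\varepsilon^2k.
\end{equation}

The torus $\C/\Z[i]$ has a holomorphic line bundle of degree one whose curvature is $-2\pi i$ times the flat area form, with a holomorphic section vanishing simply at $\tau$. Let $\vartheta$ be the pull-back of this section to $\C$. The norms of $\vartheta$ and of its covariant derivatives are periodic. Since $P^+$ is simply connected, $\vartheta(Nz)\otimes\vartheta(Nw)$ may be regarded as a holomorphic section of $\mathcal L^k$ over $P^+$. Multiply it by a fixed cut-off function, supported in $P^+$ and equal to $1$ near $P$. We obtain a section $s_k$ of $\mathcal L^k$ over $\CP$, which is $c$-bounded for some $c$ independent of $N$. Its zero set in $P$ is a grid of $m$ vertical and $m'$ horizontal disks.

\begin{lemma}\label{lem:divisor}
Let $\delta>0$. For all large $N$ there is a section $\tilde s_k$ with
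\[
|\tilde s_k-s_k|\le\delta,\qquad|\nabla(\tilde s_k-s_k)|\le\delta N,
\]
whose zero set $\widehat D$ is a smooth symplectic surface. This surface meets $\widehat\Sigma$ and $C_\infty$ transversely and positively, and is disjoint from $T_-$ and from $\widehat\Sigma\cap C_\infty$.
\end{lemma}
\begin{proof}
Apply Theorem \ref{thm:mohsen} to $\CP$, $Y$ and $C_\infty$ in turn. Take each perturbation smaller than $\delta/4$, and smaller than a quarter of each transversality constant already obtained. The result is $\eta$-transverse along all three submanifolds, with $\eta$ independent of $N$.

At a zero of this section, its derivative has a right inverse of norm $O(1/N)$, while the antilinear part of the derivative is $O(1)$. So the zero set is symplectic for large $N$. The same estimates hold for the restrictions to the $J$-holomorphic curves $\widehat\Sigma\subset Y$ and $C_\infty$, so the zeros on these curves are transverse and positive. These properties are open, and a final generic perturbation gives the disjointness.
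\end{proof}

\subsection{The link at the bottom}
Let $K_-=\widehat D\cap\partial P$.

\begin{lemma}\label{lem:bottom}
Suppose that $\delta$ is small enough and $N$ is large enough. Then $T_-\cup K_-$ is isotopic to $L(b,m)$, where $b$ is a braid word with at most $2m$ letters whose closure consists of $T_-$ and a trivial braid on $m'$ strands. The isotopy restricts to a braid isotopy of $T_-$. In particular, $T_-\cup K_-$ is non-negative.
\end{lemma}
\begin{proof}
All implied constants below are independent of $\delta$ and $N$. Within distance $c_0/2N$ of $\partial\Omega$, the norm of $\vartheta(Nz)$ is bounded below. In the coordinates $(Nz,Nw)$, the quotient $\tilde s_k/\vartheta(Nz)$ is therefore $O(\delta)$-close to $\vartheta(Nw)$ in the $C^1$ norm there. By the implicit function theorem, near the face $\partial\Omega\times Q$ the surface $\widehat D$ consists of $m'$ graphs $w=h_{w_0}(z)$, one for each $w_0\in\Xi\cap Q$, with
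\[
|h_{w_0}-w_0|=O(\delta/N),\qquad|dh_{w_0}|=O(\delta).
\]
In the same way, near $\Omega\times\partial Q$ it consists of $m$ graphs over the $w$-plane, close to the lines $\{z=z_0\}$ with $z_0\in\Xi\cap\Omega$.

Let $\varphi$ be a bump function on $\C$, equal to $1$ near $0$ and supported in the disk of radius $c_0/2$. For small $\delta$, the maps
\[
(z,w)\mapsto\Big(z,\ w-t\sum_{w_0}\varphi\big(N(w-w_0)\big)\big(h_{w_0}(z)-w_0\big)\Big),\qquad0\le t\le1,
\]
form an isotopy of $\partial\Omega\times Q$, supported in its interior, whose derivative is $O(\delta)$-close to the identity. It carries the graphs $h_{w_0}$ to the circles $\partial\Omega\times\{w_0\}$. A similar isotopy of the other face carries the remaining components of $K_-$ to the circles $\{z_0\}\times\partial Q$. These are $m$ parallel, mutually unlinked copies of the axis.

The strands $\varepsilon f_i$ of $T_-$ are carried to strands $g_i$, whose derivatives along $\partial\Omega$ differ from those of $\varepsilon f_i$ by $O(\delta)$. Choose $\delta$ so small that the functions $\ell\circ g_i$ and $\ell\circ(g_i-g_j)$ are still strictly monotone along each edge of $\Omega$. This is possible by Lemma \ref{lem:polygon}, and the choice does not depend on $N$.

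Let $b$ be the braid formed by the $g_i$ and the $m'$ constant strands, and draw its diagram using the projection $\ell$, after a small generic perturbation. Two constant strands never cross, since $\ell$ is injective on $\Xi$. Any other pair of strands crosses at most once over each edge. So $b$ has at most $E(nm'+n^2)$ letters. By \eqref{eq:thin} and \eqref{eq:count} this is at most $2m$ for large $N$. The last assertion follows from Lemma \ref{lem:axis}.
\end{proof}

Fix $\delta$ and $N$ as in Lemmas \ref{lem:divisor} and \ref{lem:bottom}. We present $L(b,m)$ as a closed braid, as in Section \ref{sec:reform}. In this braid $K_-$ has $m+m'$ strands, each closing up to its own component. Each of the $m$ vertical components links each of the $m'$ horizontal ones once, and all other linking numbers within $K_-$ vanish. Hence
\[
\slk(K_-)=2mm'-m-m'.
\]

\begin{lemma}\label{lem:euler}
The surface $D_0=\widehat D\cap P$ has no closed components, and $\chi(D_0)=-\slk(K_-)$.
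\end{lemma}
\begin{proof}
There are no closed symplectic surfaces in $\C^2$. Along $K_-$, frame the normal bundle of $D_0$ by $\partial_w$ on the horizontal components and by $\partial_z$ on the vertical ones. The relative Euler number of the normal bundle is the linking number of $K_-$ with its push-off, which is $2mm'$. Together with the tangent vector of $K_-$, this framing gives a complex frame of $T\C^2$ whose determinant winds once around each component. Since $D_0$ is symplectic, $T\C^2|_{D_0}$ is the sum of its tangent and normal bundles. Comparing relative first Chern numbers gives $m+m'=\chi(D_0)+2mm'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hat}]
Let $W\cong[0,1]\times S^3$ be the region between $\partial P$ and the sphere of radius $\rho'$, where $\rho'$ is slightly less than $\rho$. Put $D=\widehat D\cap W$, and let $e$ be the degree of $\widehat D$. The surfaces $\widehat\Sigma$ and $\widehat D$ meet $C_\infty$ transversely and positively in $d+e$ distinct points. So the link $T_+\cup K_+$ at the top of $W$, where $T_+=O_d$, is isotopic to $O_{d+e}$.

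Extend $\Sigma\cap W$ and $D$ by the traces of isotopies: at the top to the closure of $\Delta_{d+e}^2$, and at the bottom to the closed braid $L(b,m)$. On the $T$-colored links these isotopies preserve $\pm\beta$, by Corollary \ref{cor:isotopy} at the top and because the isotopy is a braid isotopy at the bottom. It remains to check the hypotheses of Proposition \ref{prop:criterion}.

Condition (3) follows from Lemma \ref{lem:bottom}, and (4) is Lemma \ref{lem:euler}. The first equality in (2) holds because $\Sigma$ is symplectic. For the second, the adjunction formula gives $\chi(\widehat D)=3e-e^2$, while $\slk(K_+)=e^2-2e$. Therefore
\[
\chi(D)=\chi(\widehat D)-e-\chi(D_0)=\slk(K_-)-\slk(K_+).
\]

For (1), the intersections are positive by Lemma \ref{lem:divisor}, and every component of $\Sigma$ meets the top. Suppose that some component $D'$ of $D$ does not. It is not closed, so its boundary is a non-empty sublink $K'\subset K_-$. Since $D'$ is disjoint from the rest of $D$, we have $\lk(K',K_-\smallsetminus K')=0$. The linking numbers listed above then force $K'=K_-$. But now $D'\cup D_0$ is a closed symplectic surface in $\C^2$, which is impossible.
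\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:lag}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Stack $\Sigma$ with the traces of the transverse isotopies used to define $\beta(T_\pm)$. We may thus assume that $T_-$ and $T_+$ are closed braids. By Lemma \ref{lem:hat} there is a hat $\Sigma'$ for $T_+$, with top $O_d$. Stacking $\Sigma'$ on $\Sigma$ gives a hat for $T_-$. Applying Theorem \ref{thm:hat} to both hats, we obtain
\[
F_\Sigma(\beta(T_+))=\pm F_\Sigma\big(F_{\Sigma'}(\beta(O_d))\big)=\pm\beta(T_-).
\]
Reducing modulo $H$ gives the statement for $\psi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:obstruct}]
On the chain level, Theorem \ref{thm:main} says that $F_\Sigma(\beta(T_+))\mp\beta(T_-)$ is the boundary of an integral chain of quantum degree $\slk(T_-)$. This persists under any change of coefficients. The claims about $\psi$ and $c$ follow because $F_\Sigma$ is $R$-linear.

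Setting $H=1$ identifies the part of $C$ of quantum degree $j$ with the level $\mathcal F_j$ of the filtered Bar-Natan complex. For $p\le0<q$, the invariant $\psi_{p,q}$ is the class of $\beta$ in the homology of $\mathcal F_{\slk+2p}/\mathcal F_{\slk+2q}$. The map $F_\Sigma$ shifts the filtration by $\slk(T_-)-\slk(T_+)$, so it sends $\psi_{p,q}(T_+)$ to $\pm\psi_{p,q}(T_-)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lag}]
We perturb $L$ to a symplectic cobordism by a standard argument; compare \cite{CGHS}. Write the symplectic form as $\omega=d(e^t\alpha)$. Near each component of $\Lambda_\pm$, choose coordinates in which $\alpha=du-v\,d\theta$, where the component is $\{u=v=0\}$ and is oriented by $\theta$.

Every component of $L$ meets $\Lambda_+$. So if $0<c_-\ll c_+$, there is a 1-form $\zeta$ on $L$ with $d\zeta>0$ which equals $c_\pm e^t d\theta$ on the two ends. Indeed, the only constraint is that the boundary integral in Stokes' theorem be positive on each component. Choose a vector field near $L$ whose contraction with $\omega$ restricts to $\zeta$ on $L$, and which equals $-c_\pm\partial_v$ on the ends. Flow $L$ along it for a short time $t_0>0$. On the compact part, $\omega$ pulls back to $t_0\,d\zeta+O(t_0^2)$, which is positive. The ends become cylinders over the curves $\{u=0,\ v=-c_\pm t_0\}$, which are the positive transverse push-offs of $\Lambda_\pm$. Theorem \ref{thm:main} applies to this surface.
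\end{proof}

\end{document}
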